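\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{ch}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\mfr}{\mathfrak m}
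\newcommand{\Escr}{\mathcal E}

\title[Uniformity of Frobenius summands]{Uniformity of Frobenius summands for invariant rings of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $R$ be the invariant ring of a representation of a reductive group in characteristic zero. We show that there is a finite set of graded $R$-modules whose reductions give, up to shift, all indecomposable summands of $R$ over $R^p$ in every sufficiently large characteristic $p$. This is the $p$-uniformity conjecture of Raedschelders, \v Spenko and Van den Bergh, who proved it for the Pl\"ucker ring of $\operatorname{Gr}(2,n)$. We obtain the same conclusion for tilting modules of covariants and for structure sheaves of GIT quotients.

For $\SL_2$ we also extend their explicit decomposition, multiplicities included, from sums of copies of the standard representation to arbitrary systems of binary forms of degree less than $p$.
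\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Frobenius summands}
Let $R$ be a reduced, finitely generated, connected graded algebra over an algebraically closed field of characteristic $p>0$. The indecomposable summands of the graded $R^p$-module $R$ are its \emph{Frobenius summands}. When $R$ is obtained by reduction from characteristic zero, one may ask how they vary with $p$. For an invariant ring $R=\Sym(W)^G$ there are two basic results.
\begin{enumerate}
\item[(i)] If $G$ is linearly reductive then, by Smith and Van den Bergh \cite{SVdB}, the Frobenius summands come from modules of covariants. In characteristic $p$ this hypothesis forces the identity component of $G$ to be a torus.
\item[(ii)] Let $G=\SL_2$ and let $W$ be the sum of $n\ge4$ copies of the standard representation, so that $R$ is the Pl\"ucker ring of $\operatorname{Gr}(2,n)$. The main theorem of Raedschelders, \v Spenko and Van den Bergh \cite[Theorems 1.4 and 6.2]{RSV1} decomposes $R$ completely. For $p\ge n-2$ there are $2n-5$ summands up to shift, and their description does not involve $p$.
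\end{enumerate}
Prompted by (ii) and by work of Bezrukavnikov and Mirkovi\'c on flag varieties \cite{BM}, these authors conjectured that such \emph{$p$-uniformity} holds for every representation of every reductive group \cite[Conjecture 1.11]{RSV1}. We prove this conjecture.

\subsection{Main results}
\subsubsection{Frobenius summands for arbitrary reductive groups}
Let $\KK$ be an algebraically closed field of characteristic zero. Finitely many objects of finite type over $\KK$ can always be defined over a finitely generated subring $A\subset\KK$. We say that a statement holds \emph{for almost all fibres} if, for some such $A$, it holds after every base change $A\to k$ with $k$ algebraically closed of characteristic $p>0$. A subscript $k$ denotes this base change. For a graded $R_k$-module $M$, we let $M^{\Fr}$ be the $R_k^p$-module obtained by transport along $\Fr:R_k\to R_k^p$.

\begin{theorem}[\S\ref{sec:inv}]\label{th:main}
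Let $G$ be a reductive group over $\KK$, not necessarily connected, and let $W$ be a finite dimensional representation. Put $S=\Sym(W)$ and $R=S^G$. There are finitely many indecomposable graded $R$-modules $M_1,\dots,M_h$ such that for almost all fibres:
\begin{enumerate}
\item $R_k=S_k^{G_k}$, and the $M_{i,k}$ are indecomposable;
\item every Frobenius summand of $R_k$ is a shift of some $M_{i,k}^{\Fr}$.
\end{enumerate}
\end{theorem}

If $A\subset A'$ then the image of $\Spec A'\to\Spec A$ contains a dense open set. So Theorem \ref{th:main} gives the conjecture for every ring of definition. No genericity assumption is made on $W$.

The proof gives more. Fix a norm on the space of weights, and write $T(\lambda)$ for the indecomposable tilting module with highest weight $\lambda$.

\begin{theorem}[\S\ref{sec:inv}]\label{th:cov}
Assume in addition that $G$ is connected.
\begin{enumerate}
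\item Let $C\ge0$. The $M_i$ can be chosen such that, for almost all fibres, every module of covariants $(T(\lambda)\otimes S_k)^{G_k}$ with $|\lambda|\le Cp$ is a direct sum of shifts of the $M_{i,k}^{\Fr}$.
\item Let $\chi$ be a character of $G$ and let $X=\Proj\bigoplus_{m\ge0}(\chi^m\otimes S)^G$ be the corresponding GIT quotient. There are finitely many coherent sheaves on $X$ such that, for almost all fibres, $\Fr_*\mathcal O_{X_k}$ is a direct sum of copies of their reductions.
\end{enumerate}
\end{theorem}

For instance, (2) applies to all GIT moduli spaces of representations of quivers without relations.

\subsubsection{Frobenius summands for binary forms}\label{sec:introSL2}
For $\SL_2$ the summands can be written down. Here we work over an algebraically closed field $k$ of characteristic $p$. Let $\dim V=2$, $G=\SL(V)$ and
\[
W=\bigoplus_{i=1}^nS^{d_i}V,\qquad F=\bigoplus_{i=1}^nS^{d_i-1}V,\qquad 1\le d_i<p.
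\]
Put $S=\Sym(W)$ and $\ell=\dim F=\sum_id_i$. We assume $\ell\ge3$, since otherwise $S^G$ is a polynomial ring. Multiplication $V\otimes F\to W$ and the isomorphism $V\cong V^*$ give a map $F\to V\otimes W$. Contracting with it we define, for $j\ge1$,
\[
K_j=\ker\bigl(\wedge^jF\otimes S(-j)\to V\otimes\wedge^{j-1}F\otimes S(-j+1)\bigr).
\]
Consider the graded tilting module
\[
\Theta=\bigotimes_{i=1}^n\ \bigoplus_{m=0}^{p-1-d_i}\Sym^m(S^{d_i}V)(-m).
\]
Let $c_{jt}$ be the number of direct summands of $\Theta_t$ isomorphic to $T(0)$ if $j$ is even, and to $T(p-2)$ if $j$ is odd. Let $G_1$ be the Frobenius kernel of $G$ and put $G^{(1)}=G/G_1$.

\begin{theorem}[\S\ref{sec:binary}]\label{th:binary}
There is an isomorphism of graded $(G^{(1)},S^p)$-modules
\begin{equation}\label{eq:binary}
S^{G_1}\cong\bigoplus_{j=1}^{\ell-3}\bigoplus_tK_j^{\Fr}(-t)^{\oplus c_{jt}}\ \oplus\ T\otimes S^p
\end{equation}
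with the following properties.
\begin{enumerate}
\item $K_1,\dots,K_{\ell-3}$ are indecomposable and not free. If some $d_i$ is odd then all of them occur. Otherwise exactly those with even index occur.
\item $T$ is the graded tilting $G^{(1)}$-module with character \eqref{eq:chT}. Its highest weights are at most $s-3$, where $s$ is the sum of the positive weights of $W$.
\end{enumerate}
\end{theorem}

Taking $G^{(1)}$-invariants in \eqref{eq:binary} decomposes $R$ over $R^p$. The summands stay indecomposable if $W$ is generic in the sense of \cite[Definition 5.1]{RSV1}, by \cite[Corollary 5.3]{RSV1}. When all $d_i=1$ there is no condition on $p$, and \eqref{eq:binary} is the decomposition of \cite[Theorem 6.2]{RSV1}. Our $K_j$ is denoted by $K_j^u$ there.

\begin{remark}
For general $G$ our method does not identify the $M_i$, does not give an explicit lower bound for $p$, and does not show that each $M_i$ occurs for every large $p$. Like the conjecture, it concerns only the first power of the Frobenius morphism.
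\end{remark}

\subsection{Proof outline}
To prove Theorem \ref{th:main} we show that the summands lie in a bounded family, and that they cannot move in it. Both steps use the action of the Weyl algebra $D$ on $S$.

Although $D$ does not commute with $G$ on $S$, it has an action on $k[G]\otimes S$ that does. Restrict this action to the part of $k[G]$ with weights of size at most $\epsilon p$, and apply the argument behind Bernstein's inequality. It follows that a summand which occurs once occurs at least a constant times $p^{\dim W}$ times. The total number of generators is at most $p^{\dim W}$, so each summand has a bounded number of generators (\S\ref{sec:bound}).

Frobenius pushforwards can have self-extensions, as already happens for $\operatorname{Gr}(2,n)$. We therefore extend our modules to an infinitesimal neighbourhood of the zero section inside the zero fibre of the moment map (\S\ref{sec:split}). For a neighbourhood of a certain order, independent of $p$, every first order deformation of the extended module is trivial on the zero section (\S\ref{sec:rigid}). A constructibility argument finishes the proof (\S\ref{sec:proof}).

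Theorem \ref{th:binary} is proved separately, by the method of \cite{RSV1}. The main additional input is Lemma \ref{lem:period}.

\subsection{Relation with earlier work}
For $\operatorname{Gr}(2,n)$ and $p\ge\max(n-2,3)$, the summands for higher powers of Frobenius were found in \cite{RSV2}, and their multiplicities were recently computed by Lyle \cite{Ly}. Both papers are specific to that family of invariant rings.

The idea of extending $\Fr_*\mathcal O$ to a splitting bundle on the cotangent bundle and exploiting its rigidity comes from \cite{BMR,BM}. It is used for Hamiltonian reductions in \cite{BFG} and for symplectic resolutions in \cite{Ka}. In our situation there need not be a symplectic resolution, and finiteness comes from \S\ref{sec:bound} instead. The commutator argument in that section is Joseph's proof of Bernstein's inequality; see \cite[Chapter 9]{Co}. Lemma \ref{lem:AR} is an elementary instance of the uniform Artin--Rees property for syzygies studied in \cite{AHS}. Lemma \ref{lem:period} is a version for Frobenius kernels of the periodicity theorem of Almkvist and Fossum \cite{AF}.

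\section{Notation and conventions}\label{sec:not}
We use the standard notation $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ for simple, Weyl and induced modules. Modules with a good filtration have no higher $G$-cohomology. They are closed under tensor products and under cokernels of injections \cite[II.4]{Ja}.

The superscript $\Fr$ denotes the Frobenius twist, with degrees multiplied by $p$. For a graded $G$-algebra $B$ it identifies graded $(G,B)$-modules with those graded $(G^{(1)},B^{\Fr})$-modules that live in degrees divisible by $p$. If $B$ is reduced then $B^{\Fr}=B^p$. We write $Q_{G_1}=Q/\gfr Q$ for coinvariants, where $\gfr=\Lie G$. Graded modules over commutative rings are finitely generated unless the context says otherwise. Their decompositions are taken in the graded category, where the Krull--Schmidt theorem holds. The symbol $\Hom$ includes maps of all degrees.

In \S\S\ref{sec:prel}--\ref{sec:proof}, $G$ is the product of a torus and a simply connected semisimple group. We fix a split form of $G$ and a form of $W$ over $\ZZ$, and put
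\[
d=\dim W,\qquad g=\dim G.
\]
When working over $k$ we drop the subscript $k$, and write
\[
S^\vee=\Hom_{S^p}(S,S^p),\qquad \bar S=S/S^p_{>0}S.
\]
We take the norm on weights to be Euclidean and invariant under the Weyl group. A $G$-module has \emph{radius} $\le c$ if all its weights have norm $\le c$. Fix $w\ge1$ such that $W$ has radius $\le w$. ``Bounded'' means bounded independently of $p$.

\section{Preliminaries}\label{sec:prel}
\subsection{Modules of small radius}
\begin{lemma}\label{lem:small}
There is $0<\epsilon\le1$ such that the following hold for $p\gg0$.
\begin{enumerate}
\item Every $G$-module of radius $\le\epsilon p$ is a direct sum of modules $L(\lambda)=\Delta(\lambda)=\nabla(\lambda)$ with $|\lambda|\le\epsilon p$.
\item These $L(\lambda)$ are simple and pairwise non-isomorphic over $G_1$.
\item $\Sym(W)$ and $\Sym(W^*)$ have good filtrations.
\end{enumerate}
\end{lemma}
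\begin{proof}
For small $\epsilon$ and large $p$, the dominant weights of norm $\le\epsilon p$ lie in the fundamental alcove and are distinct modulo $p$. Hence (1) follows from \cite[II.4.13, II.5.6]{Ja}, and (2) from \cite[II.3.10, II.3.15]{Ja}. The Koszul complex resolves $\Sym^mW$ by the modules $\wedge^iW\otimes\Sym^{m-i}W$, $i\ge1$. By induction on $m$, $\Sym(W)$ therefore has a good filtration whenever all $\wedge^iW$ do, as observed in \cite{AJ}. Thus (3) follows from (1).
\end{proof}

\subsection{Reduction modulo $p$}
\begin{definition}
Suppose that for almost all fibres we are given a collection of graded $(G^{(1)},S^p)$-modules. This family is \emph{uniform} if there is a finite list of graded $(G,S)$-modules $N$ over $\KK$ such that, for almost all fibres, every member is a direct sum of shifts of the $N_k^{\Fr}$. Uniform families of $R^p$-modules are defined in the same way.
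\end{definition}

\begin{lemma}\label{lem:summand}
The list of a uniform family can be chosen such that the $N$, and for almost all fibres the $N_k$, are indecomposable. In particular the direct summands of the members of a uniform family again form a uniform family.
\end{lemma}
\begin{proof}
Replace the modules in the list by their indecomposable summands. The degree zero endomorphisms of $N$ are the solutions of a finite system of linear equations, so for suitable $A$ their formation commutes with base change. Over $\KK$ they form the direct sum of the scalars and a nilpotent ideal. This remains so over a suitable $A$, and hence over $k$. The last assertion follows by Krull--Schmidt.
\end{proof}

\begin{lemma}\label{lem:basechange}
Let $N$ be a graded $(G,S)$-module over $\KK$. For almost all fibres we have $R_k=S_k^{G_k}$ and $\Hom_{G,S}(N,S)_k=\Hom_{G_k,S_k}(N_k,S_k)$.
\end{lemma}
\begin{proof}
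Let $U$ be a $G$-lattice over $\ZZ$. By Seshadri's theorem \cite[Theorem 2]{Se}, $(U\otimes S_\ZZ)^G$ is a finitely generated module over the finitely generated ring $S_\ZZ^G$. It is saturated in $U\otimes S_\ZZ$, so its reduction embeds in $(U_k\otimes S_k)^{G_k}$. For $p\gg0$ the module $U_k\otimes S_k$ has a good filtration, so the Hilbert series of its invariants is determined by its character. Hence the embedding is an equality.

Now choose a presentation $U^1\otimes S\to U^0\otimes S\to N\to0$ with $U^0,U^1$ defined over $\ZZ$. Then $\Hom_{G,S}(N,S)$ is the kernel of $(U^{0*}\otimes S)^G\to(U^{1*}\otimes S)^G$. By generic freeness we may assume that the cokernel of this map is free over $A$. The kernel then commutes with base change.
\end{proof}

\subsection{The Weyl algebra and the moment map}
Let $x_1,\dots,x_d$ be a basis of $W$ and $\partial_1,\dots,\partial_d$ the dual basis of $W^*$. They generate the Weyl algebra $D$, which as a $G$-module equals $S\otimes\Sym(W^*)$. Put $\Pi=\Sym(W\oplus W^*)$. We grade $D$ and $\Pi$ by placing $W$ in degree $1$ and $W^*$ in degree $-1$.

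We recall the following from \cite[\S\S1.3, 2.2]{BMR}. The centre of $D$ is $Z=k[x_i^p,\partial_i^p]=\Pi^{\Fr}$, and $D$ is free over $Z$. We have $D/(\partial_1^p,\dots,\partial_d^p)=\End_{S^p}(S)$. Finally, a vector field $v=\sum f_i\partial_i$ satisfies $v^p-v^{[p]}=\sum f_i^p\partial_i^p$.

The action map $\gfr\to W\otimes W^*$ may be viewed as a map $\mu:\gfr\to\Pi$ or as a map $\tau:\gfr\to D$. An element $\xi\in\gfr$ acts on $S$ as $\tau(\xi)$ and on $D$ as $[\tau(\xi),-]$. By the formula above,
\begin{equation}\label{eq:pcurv}
\tau(\xi)^p-\tau(\xi^{[p]})=\mu(\xi)^{\Fr}.
\end{equation}
We write $\mfr$ both for the ideal of $\Pi$ generated by $W^*$ and for the corresponding ideal $(\partial_1^p,\dots,\partial_d^p)$ of $Z$. For $r\ge1$ put
\[
\Lambda=\Pi/(\mu(\gfr)),\qquad\Lambda_r=\Lambda/\mfr^r\Lambda,\qquad Z_r=\Lambda_r^{\Fr},\qquad D_r=D\otimes_ZZ_r.
\]
The ring $\Lambda_r$ is defined over $\ZZ$ and is finite over $S$. So its graded pieces are finite dimensional, and the graded Nakayama lemma holds for it. We have $\Lambda_1=S$ and $D_1=\End_{S^p}(S)$.

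\section{Statement of the main decomposition result}
We work with coinvariants because they commute with restriction to subschemes. Invariants are recovered by duality: for a representation $U$,
\begin{equation}\label{eq:dual}
(U\otimes S)^{G_1}=\Hom_{S^p}\bigl((U^*\otimes S^\vee)_{G_1},S^p\bigr).
\end{equation}

\begin{theorem}\label{th:equiv}
Let $C\ge0$. The modules $(T(\lambda)^*\otimes S^\vee)_{G_1}$ with $|\lambda|\le Cp$ form a uniform family.
\end{theorem}

The proof ends in \S\ref{sec:proof}. We first reduce to representations satisfying the following condition.
\begin{enumerate}
\item[(F)] For $p\gg0$, $\mu$ maps a basis of $\gfr$ to a regular sequence in $\Pi$.
\end{enumerate}

\begin{lemma}\label{lem:reduce}
It suffices to prove that $(S^\vee)_{G_1}$ is uniform whenever (F) holds.
\end{lemma}
\begin{proof}
Let $W'$ be another representation and $S'=\Sym(W')$. Then
\[
((S\otimes S')^\vee)_{G_1}\otimes_{S'^p}k=(\bar S'^{\,*}\otimes S^\vee)_{G_1}.
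\]
If $((S\otimes S')^\vee)_{G_1}$ is uniform with list $\{N\}$, then the right-hand side is uniform with list $\{N\otimes_{S'}\KK\}$. By Lemma \ref{lem:summand} it is enough to find $W'$ such that $W\oplus W'$ satisfies (F), and such that for $p\gg0$ every $T(\lambda)$ with $|\lambda|\le Cp$ is a summand of a graded piece of $\bar S'$.

Choose a faithful representation $V$ and elements $v_i\in V$, $\phi_i\in V^*$ ($1\le i\le g$), all defined over $\ZZ$, such that the functionals $\xi\mapsto\phi_i(\xi v_i)$ form a basis of $\gfr_{\mathbb Q}^*$. Let $V^{\oplus g}$ be a summand of $W'$. On the $g$-dimensional space of points $(t_i\phi_i,t_iv_i)_i$ we have $\mu(\xi)=\sum_it_i^2\phi_i(\xi v_i)$. For $p\gg0$ the cone defined by $\mu(\gfr)$ meets this space only in the origin, so it has codimension $g$. This gives (F).

Let $\lambda_i$ run through the fundamental weights, a basis of the characters of $G$, and the negatives of that basis. There is an integer $b$, independent of $p$, such that every dominant $\lambda$ with $|\lambda|\le Cp$ equals $\sum_i\sum_{j=1}^ba_{ij}\lambda_i$ with $0\le a_{ij}<p$. Let $\bigoplus_i\Delta(\lambda_i)^{\oplus b}$ be a summand of $W'$. Then $\bigotimes_{i,j}\Sym^{a_{ij}}\Delta(\lambda_i)$ is a summand of $\bar S'$. It is also a summand of a tensor product of the $\Delta(\lambda_i)$, so for $p\gg0$ it is tilting. Its highest weight is $\lambda$, so it has $T(\lambda)$ as a summand.
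\end{proof}

\section{An equivariant splitting of the Weyl algebra}\label{sec:split}
A graded $(G,D_r)$-module is \emph{strongly equivariant} if every $\xi\in\gfr$ acts on it as $\tau(\xi)$. An example is $S$.

\begin{proposition}\label{prop:split}
Fix $r\ge1$. For $p\gg0$ there is a strongly equivariant $D_r$-module $P$ which is graded free over $Z_r$ and satisfies $P/\mfr P=S$ and $D_r=\End_{Z_r}(P)$.
\end{proposition}
\begin{proof}
For $r=1$ take $P=S$. Suppose that a module $P'$ has been constructed for $r-1$, and let $I=\ker(Z_r\to Z_{r-1})$, so $I^2=0$. The graded projective $D_{r-1}$-module $P'$ lifts to a graded projective $D_r$-module $P$. It is graded free over $Z_r$. The map $D_r\to\End_{Z_r}(P)$ between free $Z_r$-modules is bijective, since it is so modulo $I$. In particular $\End_{D_r}(P)=Z_r$. It remains to lift the $G$-action.

For a commutative $k$-algebra $B$, let $\Gamma(B)$ be the group of pairs $(\gamma,\phi)$ of the following kind: $\gamma\in G(B)$, and $\phi$ is a degree zero $B$-linear automorphism of $P\otimes B$ which lifts the action of $\gamma$ on $P'\otimes B$ and satisfies $\phi(ay)=\gamma(a)\phi(y)$ for $a\in D_r$. Since $P$ is projective, every $\gamma$ admits such a $\phi$. The kernel of $\Gamma(B)\to G(B)$ is $1+I_0\otimes B$, where $I_0$ is the degree zero part of $I$. Lifting the universal point of $G$, we see that $\Gamma$ is an affine algebraic group. It is an extension of $G$ by the vector group $I_0$, with its natural $G$-action.

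By \eqref{eq:pcurv}, $\tau:\gfr\to D_r$ is a homomorphism of restricted Lie algebras. It therefore defines a $G_1$-action on $P$. This action lifts the one on $P'$, and it is compatible with the action of $\gfr$ on $D_r$ by commutators. We obtain a section $\sigma:G_1\to\Gamma$. For $(\gamma,\phi)\in\Gamma(B)$ we have
\[
\phi\,\tau(\xi)\,\phi^{-1}=\tau(\operatorname{Ad}(\gamma)\xi).
\]
A representation of $G_1$ is determined by its differential, so $\sigma(G_1)$ is normal in $\Gamma$.

The quotient $\Gamma/\sigma(G_1)$ is an extension of $G^{(1)}$ by $I_0$. As $G^{(1)}$ is affine, it is trivial as an $I_0$-torsor, so it is described by a class in $H^2(G^{(1)},I_0)$. Now $I_0$ is the Frobenius twist of a quotient of $\Sym^{r-1}W\otimes\Sym^{r-1}W^*$. Hence $H^2(G^{(1)},I_0)=0$ for $p\gg0$, by Lemma \ref{lem:small}(1). Choose a splitting. Its inverse image in $\Gamma$ contains $\sigma(G_1)$ and maps isomorphically onto $G$. This is the required action.
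\end{proof}

By Morita theory, $P\otimes_{Z_r}-$ is an exact and fully faithful functor from graded $(G^{(1)},Z_r)$-modules to strongly equivariant $D_r$-modules. The dual $P^\vee=\Hom_{Z_r}(P,Z_r)$ is a right $D_r$-module, and $\gfr P^\vee=P^\vee\tau(\gfr)$. We define
\[
\Escr=(P^\vee)_{G_1},\qquad Y=D/D\tau(\gfr).
\]
By \eqref{eq:pcurv}, $Y$ is annihilated by $\mu(\gfr)^{\Fr}$. Since $P\otimes_{Z_r}P^\vee=D_r$, we obtain
\begin{equation}\label{eq:E}
\Escr/\mfr\Escr=(S^\vee)_{G_1},\qquad P\otimes_{Z_r}\Escr=Y/\mfr^rY.
\end{equation}

\section{Bounding the summands}\label{sec:bound}
In this section $r$ is fixed and $p\gg0$. For a graded $Z_r$-module $Q$, let $\nu(Q)=\dim Q\otimes_{Z_r}k$ be its minimal number of generators.

\begin{proposition}\label{prop:bound}
Put $m=\lfloor\epsilon p/(2w)\rfloor$. Every indecomposable summand $M$ of the graded $(G^{(1)},Z_r)$-module $\Escr$ satisfies
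\[
\nu(M)\le\sqrt{(2d)!}\,(p/m)^d.
\]
In particular $\nu(M)$ is bounded.
\end{proposition}
\begin{proof}
\emph{Step 1: an action of $D$ that commutes with $G$.} View $k[G]\otimes P^\vee$ as the space of morphisms $f:G\to P^\vee$. It is a $(G,Z_r)$-module, with $Z_r$ acting pointwise and $(\eta f)(\gamma)=\eta\cdot f(\eta^{-1}\gamma)$ for $\eta\in G$. For $a\in D$ put
\[
(f*a)(\gamma)=f(\gamma)\,\gamma(a).
\]
This is a right action of $D$ by endomorphisms of the $(G,Z_r)$-module $k[G]\otimes P^\vee$.

Let $O_i$ be the largest submodule of the left regular representation $k[G]$ of radius $\le iw$. Then $O_0=k$ and $O_iO_j\subset O_{i+j}$, and $O_1$ contains the matrix coefficients of $W\oplus W^*$. Let $D_{\le j}$ be the span of the products of at most $j$ elements of $W\oplus W^*$. It follows that
\[
(O_i\otimes P^\vee)*D_{\le j}\subset O_{i+j}\otimes P^\vee.
\]
For $i\le2m$, Lemma \ref{lem:small}(1) and Frobenius reciprocity give
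\[
O_i\cong\bigoplus_{|\lambda|\le iw}L(\lambda)^{\oplus\dim L(\lambda)}.
\]
In particular the inclusions $O_0\subset\dots\subset O_{2m}$ split. Put $Q_i=(O_i\otimes P^\vee)_{G_1}$. We obtain split inclusions
\[
\Escr=Q_0\subset Q_1\subset\dots\subset Q_{2m}
\]
of graded $(G^{(1)},Z_r)$-modules. For $i+j\le2m$, each $a\in D_{\le j}$ gives a homomorphism $Q_i\to Q_{i+j}$. These homomorphisms are compatible with sums, products and the inclusions.

\emph{Step 2: the number of generators of $Q_{2m}$.} Since $P^\vee\otimes_{Z_r}k=\bar S^*$, the dual of $Q_{2m}\otimes_{Z_r}k$ is $\Hom_{G_1}(O_{2m},\bar S)$. Hence
\begin{equation}\label{eq:upper}
\nu(Q_{2m})=\sum_{|\lambda|\le2mw}\dim L(\lambda)\cdot\dim\Hom_{G_1}(L(\lambda),\bar S)\le\dim\bar S=p^d.
\end{equation}
Indeed, by Lemma \ref{lem:small}(2) the sum is the dimension of a submodule of the $G_1$-socle of $\bar S$.

\emph{Step 3: the multiplicity of $M$ in $Q_{2m}$.} In this step $\Hom$ refers to $(G^{(1)},Z_r)$-modules. As $M$ is indecomposable and is not isomorphic to a non-trivial shift of itself, the non-invertible homogeneous elements of $\Hom(M,M)$ span an ideal $J$ of codimension one. Put
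\[
\Psi(Q)=\Hom(M,Q)/\{f\mid hf\in J\text{ for all }h\in\Hom(Q,M)\}.
\]
This is a $k$-linear functor for homomorphisms of all degrees. The dimension of $\Psi(Q)$ is the number of summands in a decomposition of $Q$ that are shifts of $M$. With $V_i=\Psi(Q_i)$ we have
\[
0\ne V_0\subset V_1\subset\dots\subset V_{2m},\qquad V_i*D_{\le j}\subset V_{i+j}\quad(i+j\le2m).
\]

We claim that $V_j*a\ne0$ for $j\le m$ and $0\ne a\in D_{\le j}$. This is clear if $a$ is a scalar. Otherwise $a$ is not central, because $j<p$. So there is $b\in W\oplus W^*$ with $0\ne[a,b]\in D_{\le j-1}$. If $V_j*a=0$ then $V_{j-1}*[a,b]=0$, which is excluded by induction on $j$. This proves the claim.

Thus $D_{\le m}$ embeds in $\Hom_k(V_m,V_{2m})$, and
\[
(\dim V_{2m})^2\ge\dim D_{\le m}=\binom{m+2d}{2d}\ge\frac{m^{2d}}{(2d)!}.
\]
On the other hand $\nu(M)\dim V_{2m}\le\nu(Q_{2m})\le p^d$ by \eqref{eq:upper}. The proposition follows.
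\end{proof}

\begin{corollary}\label{cor:bounded}
There is a finite set of pairs $(U^0,U^1)$ of finite graded sums of Weyl modules over $\ZZ$, concentrated in degrees $[0,d]$, with the following property. For $p\gg0$, every indecomposable summand of $\Escr$ is a shift of $E^{\Fr}$, where $E$ is the cokernel of a degree zero map of $(G,\Lambda_r)$-modules
\begin{equation}\label{eq:pres}
U^1\otimes\Lambda_r\to U^0\otimes\Lambda_r
\end{equation}
for one of these pairs.
\end{corollary}
\begin{proof}
Consider the free presentation $\gfr\otimes P^\vee\to P^\vee\to\Escr\to0$. It shows that $\Tor_i^{Z_r}(\Escr,k)$ lives in degrees $[-d(p-1),0]$ for $i=0,1$. It also shows that $\Escr\otimes_{Z_r}k$ has radius $\le d(p-1)w$.

An indecomposable summand of $\Escr$ lives in a single residue class of degrees modulo $p$. So it is a shift of $E^{\Fr}$, where $E$ has generators and relations in degrees $[0,d]$ and $E\otimes_{\Lambda_r}k$ has radius $\le dw$. By Proposition \ref{prop:bound} the number of generators is bounded.

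Let $U^0=\bigoplus_{i=0}^dE_i$. Let $U^1$ be the part in degrees $[0,d]$ of the kernel of the surjection $U^0\otimes\Lambda_r\to E$. Then $U^1$ generates that kernel. Both $U^0$ and $U^1$ have bounded dimension and bounded radius, so Lemma \ref{lem:small}(1) finishes the proof.
\end{proof}

\section{A rigidity result}\label{sec:rigid}
In this section we assume (F) and $p\gg0$.

\begin{definition}
A graded $(G,\Lambda_r)$-module $E$ is \emph{weakly rigid} if, for every exact sequence $0\to E\to E'\to E\to0$ of such modules, the surjection $E'/\mfr E'\to E/\mfr E$ splits. We use the same term for $(G^{(1)},Z_r)$-modules.
\end{definition}

Weak rigidity passes to direct summands, as one sees by adding a split extension of the complement. It is unaffected by shifts and by $(-)^{\Fr}$.

\begin{proposition}\label{prop:rigid}
If $r=1+(g+1)(d+g)$ then $\Escr$ is weakly rigid.
\end{proposition}

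The proof needs two lemmas. Consider the Chevalley--Eilenberg complex of $(G,D)$-modules
\begin{equation}\label{eq:CE}
0\to C_g\to\dots\to C_0\to Y\to0,\qquad C_i=D\otimes\wedge^i\gfr.
\end{equation}
For the filtration by order of differential operators, its associated graded complex is the Koszul complex of $\mu$. So by (F) it is exact. In particular $Y$ has projective dimension $\le g$ over $Z$. Hence $Y$ is a maximal Cohen--Macaulay module over the complete intersection $\Lambda^{\Fr}$.

We say that an inverse system $(Q_a)_{a\ge1}$ \emph{dies in $c$ steps} if all maps $Q_{a+c}\to Q_a$ are zero. Suppose that $Q'\to Q\to Q''$ is exact and that the outer systems die in $c'$ and $c''$ steps. Then $Q$ dies in $c'+c''$ steps.

\begin{lemma}\label{lem:AR}
Let $N$ be a maximal Cohen--Macaulay $\Lambda^{\Fr}$-module. For $i\ge1$ the system $\Tor_i^Z(N,Z/\mfr^a)$ dies in $g$ steps.
\end{lemma}
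\begin{proof}
First let $N=\Lambda^{\Fr}$ and compute $\Tor$ with the Koszul complex of $\mu(\gfr)^{\Fr}$. Its differential raises the degree in the variables $\partial_j^p$ by one. Decompose a cycle modulo $\mfr^{a+1}$ as $z_0+\dots+z_a$ according to this degree. Then $z_0,\dots,z_{a-1}$ are cycles in the Koszul complex itself, and hence boundaries. So in this case the system dies in one step.

For general $N$ we show by descending induction on $i\le g+1$ that $g+1-i$ steps suffice. For $i=g+1$ the system is zero. Since $\Lambda^{\Fr}$ is Gorenstein, there is an exact sequence $0\to N\to N_0\to N'\to0$ with $N_0$ free over $\Lambda^{\Fr}$ and $N'$ maximal Cohen--Macaulay or zero. The induction step follows from the exact sequence
\[
\Tor_{i+1}^Z(N',Z/\mfr^a)\to\Tor_i^Z(N,Z/\mfr^a)\to\Tor_i^Z(N_0,Z/\mfr^a).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:die}
The system $H^1(G,Y/\mfr^aY)$ dies in $(g+1)(d+g)$ steps.
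\end{lemma}
\begin{proof}
By inspection of monomials,
\[
\mfr^{a+d}D\subset S\otimes\Sym^{\ge(a+d)p}(W^*)\subset\mfr^aD.
\]
The middle term and $\wedge^i\gfr$ have good filtrations by Lemma \ref{lem:small}. So for $j\ge1$ the system $H^j(G,\mfr^aC_i)$ dies in $d$ steps.

Break \eqref{eq:CE} into exact sequences $0\to B_{i+1}\to C_i\to B_i\to0$, with $B_0=Y$ and $B_{g+1}=0$. We claim that for all $j\ge1$ the system $H^j(G,\mfr^aB_i)$ dies in $e_i=(g+1-i)(d+g)$ steps. Assume this for $i+1$. We have
\[
(B_{i+1}\cap\mfr^aC_i)/\mfr^aB_{i+1}=\Tor_{i+1}^Z(Y,Z/\mfr^a).
\]
So Lemma \ref{lem:AR} gives
\[
B_{i+1}\cap\mfr^{a+g}C_i\subset\mfr^aB_{i+1}\subset B_{i+1}\cap\mfr^aC_i.
\]
Hence $H^{j+1}(G,B_{i+1}\cap\mfr^aC_i)$ dies in $e_{i+1}+g$ steps. The claim for $i$ now follows from the exact sequence
\[
H^j(G,\mfr^aC_i)\to H^j(G,\mfr^aB_i)\to H^{j+1}(G,B_{i+1}\cap\mfr^aC_i).
\]
Finally, $Y$ has a good filtration by \eqref{eq:CE}. Therefore $H^1(G,Y/\mfr^aY)\cong H^2(G,\mfr^aY)$, and we apply the claim with $i=0$.
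\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Put $Y_a=Y/\mfr^aY$. Let $0\to\Escr\to\Escr'\to\Escr\to0$ be exact. Tensoring with $P$ and using \eqref{eq:E}, we obtain an exact sequence of strongly equivariant modules
\[
0\to Y_r\xrightarrow{\ \iota\ }Y'\to Y_r\to0.
\]
The obstruction to lifting $1\in Y_r^G$ to an invariant of $Y'$ lies in $H^1(G,Y_r)$. By Lemma \ref{lem:die} its image in $H^1(G,Y_1)$ is zero. So $1$ lifts to an invariant of $Y'/\iota(\mfr Y_r)$, which we may take of degree zero. Let $y$ be its image in $Y'/\mfr Y'$.

By strong equivariance $\tau(\gfr)y=0$. Therefore $a\mapsto ay$ defines a graded $(G,D)$-linear section of $Y'/\mfr Y'\to Y_1$. The functor $P\otimes_{Z_r}-$ is fully faithful and commutes with reduction modulo $\mfr$. Hence $\Escr'/\mfr\Escr'\to\Escr/\mfr\Escr$ splits.
\end{proof}

\section{Proof of the main decomposition result}\label{sec:proof}
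\begin{proof}[Proof of Theorem \ref{th:equiv}]
By Lemma \ref{lem:reduce} we may assume (F) and $\lambda=0$. Take $r$ as in Proposition \ref{prop:rigid}; it does not depend on $p$. By that proposition and Corollary \ref{cor:bounded}, $\Escr$ is a direct sum of shifts of modules $E^{\Fr}$, where $E$ is weakly rigid and has a presentation \eqref{eq:pres} of one of finitely many types. By \eqref{eq:E}, $(S^\vee)_{G_1}$ is the sum of the corresponding shifts of the $(E/\mfr E)^{\Fr}$. It remains to apply the next lemma.
\end{proof}

\begin{lemma}
Fix $r$ and a pair $(U^0,U^1)$ as in Corollary \ref{cor:bounded}. There is a finite list of graded $(G,S)$-modules $N$ over $\KK$ such that the following holds for almost all fibres. If $E$ is weakly rigid and has a presentation \eqref{eq:pres}, then $E/\mfr E\cong N_k$ for some $N$ in the list.
\end{lemma}
\begin{proof}
After inverting finitely many primes, the maps \eqref{eq:pres} are parametrized by a scheme of finite type over $\ZZ$. Let $E$ now denote the universal cokernel, and put $\bar E=E/\mfr E$. By Noetherian induction it suffices to prove the assertion for the points of a dense open subset of a given integral subscheme $X$. If $X$ has positive characteristic we discard that prime. Otherwise we shrink $X$ until the following hold.
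\begin{enumerate}
\item[(a)] $X$ is affine and smooth over $\ZZ$, and $E$ and $\bar E$ are flat over $X$.
\item[(b)] $\bigoplus_{i=0}^d\bar E_i\cong U\otimes\mathcal O(X)$ as graded $G$-modules, where $U$ is a graded sum of Weyl modules over $\ZZ$.
\item[(c)] In all characteristics occurring on $X$, the group of graded $G$-automorphisms of $U$ is the product $H$ of the general linear groups of the multiplicity spaces of $U$.
\end{enumerate}
Condition (b) can be achieved because it holds at the generic point, which has characteristic zero. Condition (c) follows from Lemma \ref{lem:small}(1).

Multiplication by $W$ on $\bar E$ defines a morphism
\[
f:X\to\mathbb M=\bigoplus_{i<d}\Hom(W\otimes U_i,U_{i+1}).
\]
The modules $\bar E_x$ have generators and relations in degrees $[0,d]$. So two geometric points $x,x'$ with $f(x')\in H\cdot f(x)$ satisfy $\bar E_x\cong\bar E_{x'}$.

Let $T_x$ be the tangent space at $x$ of the fibre of $X$ over $\ZZ$, and consider the condition
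\begin{equation}\label{eq:tangent}
df(T_x)\subset\Lie(H)\cdot f(x).
\end{equation}
It holds if $E_x$ is weakly rigid. To see this, view $v\in T_x$ as a point of $X$ with values in $k[\varepsilon]/(\varepsilon^2)$. By (a), $E_v$ is a self-extension of $E_x$, so $\bar E_v\to\bar E_x$ has a section. Again by (a), this section induces an isomorphism $\bar E_x\otimes k[\varepsilon]/(\varepsilon^2)\to\bar E_v$ which is the identity modulo $\varepsilon$. In degrees $[0,d]$ this isomorphism is given by an element of $\Lie(H)$ that maps $f(x)$ to $df(v)$.

Shrink $X$ further, so that the dimensions of $\Lie(H)\cdot f(x)$ and of $\Lie(H)\cdot f(x)+df(T_x)$ are independent of $x$. Then \eqref{eq:tangent} holds either nowhere or everywhere. In the first case no $E_x$ is weakly rigid and there is nothing to prove.

In the second case let $e$ be the common dimension, and let $X'$ be an irreducible component of $X_\KK$. The map $H_\KK\times X'\to\mathbb M_\KK$, $(\eta,x)\mapsto\eta f(x)$, has a differential of constant rank $e$. As $\KK$ has characteristic zero, the closure of its image is irreducible of dimension $e$, and each orbit $H\cdot f(x)$ with $x\in X'$ has dimension $e$. All these orbits are therefore dense in that closure, so they coincide.

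Thus there are finitely many $x_j\in X(\KK)$ with $f(X_\KK)\subset\bigcup_jH\cdot f(x_j)$. By Chevalley's constructibility theorem this inclusion holds for almost all fibres. The modules $\bar E_{x_j}$ form the required list.
\end{proof}

\section{Decomposition of the invariant ring}\label{sec:inv}
\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:cov}]
Assume first that $G$ is connected. Passing to a finite central cover does not change the invariants, so we may assume that $G$ is as in \S\ref{sec:not}. Let $\{N\}$ be a list as in Theorem \ref{th:equiv}, and take $G^{(1)}$-invariants in \eqref{eq:dual}. We find that $(T(\lambda)\otimes S_k)^{G_k}$ is a direct sum of shifts of the modules $\Hom_{G_k,S_k}(N_k,S_k)^{\Fr}$. By Lemma \ref{lem:basechange}, these modules of covariants form a uniform family with list $\{\Hom_{G,S}(N,S)\}$. Lemma \ref{lem:summand} now gives Theorem \ref{th:cov}(1), and for $\lambda=0$ it gives Theorem \ref{th:main}.

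For Theorem \ref{th:cov}(2), note that $\Fr_*\mathcal O_{X_k}$ is the sheaf associated with
\[
\bigoplus_{m\ge0}(\chi^{pm}\otimes S_k)^{G_k}=\bigoplus_{m\ge0}\bigl((\chi^m)^{\Fr}\otimes S_k^{G_1}\bigr)^{G^{(1)}},
\]
graded by $m$. By \eqref{eq:dual} this is a direct sum of Frobenius twists of the modules $\bigoplus_m\Hom_{G_k,S_k}(N_k,\chi^m\otimes S_k)$. These commute with reduction, by Lemma \ref{lem:basechange} applied to the representation $W\oplus\chi$.

Finally let $G$ be arbitrary, with identity component $G^\circ$, and put $R^\circ=S^{G^\circ}$. We may assume that the order of $G/G^\circ$ is invertible in $A$. Then the formation of $R=(R^\circ)^{G/G^\circ}$ commutes with reduction, and $R_k$ is a direct summand of the $R_k$-module $R_k^\circ$. Since $R^\circ$ is finite over $R$, the connected case shows that $R_k^\circ$ is uniform as an $R_k^p$-module. We conclude by Lemma \ref{lem:summand}, whose proof applies to any finitely generated connected graded algebra.
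\end{proof}

\section{Binary forms}\label{sec:binary}
We now prove Theorem \ref{th:binary}, with the notation of \S\ref{sec:introSL2}. Let $B\subset G$ be the Borel subgroup with negative root, $U$ its unipotent radical and $\omega$ the fundamental weight. Let $x_i\in S^{d_i}V$ be a highest weight vector. Dividing $S$ by the remaining weight vectors of the $S^{d_i}V$ gives a $B$-algebra $S_+=k[x_1,\dots,x_n]$. Following \cite{RSV1} we put
\[
M_j=\Ind_B^G((j\omega)\otimes S_+).
\]
For $i<p$ the modules $\wedge^i(S^aV)$ and $\Sym^i(S^aV)$ are summands of $(S^aV)^{\otimes i}$, and $\wedge^p(S^{p-1}V)$ is trivial. Hence $\Theta$, $\wedge^iF$ and $\wedge^iW$ are tilting. As in Lemma \ref{lem:small}, it follows that $S$ has a good filtration.

\subsection{A periodicity result}
\begin{lemma}\label{lem:period}
There is a surjection of graded $(B,S^p)$-modules $\theta:S\to\Theta\otimes S_+^p$ whose kernel is projective over $B_1$.
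\end{lemma}
\begin{proof}
A $U_1$-module is a module over $k[\delta]/(\delta^p)$, and in this proof ``free'' refers to that ring. A $B_1$-module is projective if it is free. By taking tensor products we reduce to $W=S^aV$ with $1\le a<p$. Then $S_+=k[x]$ and $\Theta=S/S_{\ge p-a}$. Define $\theta$ as the composition
\[
S\to S\otimes S\to\Theta\otimes k[x]\to\Theta\otimes k[x^p].
\]
Here the first map is the comultiplication, the second is the quotient map, and the third kills the $x^i$ with $p\nmid i$. All three are $B$-equivariant. Since $y^p=0$ in $\Theta$ for $y\in W$, the composition is $S^p$-linear.

Put $Q=S/x^pS$. Modulo $x^p$, the map $\theta$ becomes the projection $Q\to\Theta$. As $x^p$ is a $U_1$-invariant nonzerodivisor on both sides, $\theta$ is surjective and its kernel is filtered by shifts of $Q_{\ge p-a}$. So we must show that $Q_m$ is free for $m\ge p-a$. We use descending induction on $a$.

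Let $a=p-1$. Then $W$ is free, and so is $\wedge^iW$ for $0<i<p$. For $m\ne0,p$ the Koszul complex
\[
0\to\wedge^pW\otimes Q_{m-p}\to\dots\to W\otimes Q_{m-1}\to Q_m\to0
\]
is exact. Since free modules are injective, $Q_m$ is free if $Q_{m-p}$ is. This leaves $m=p$. The Koszul complex of $S$ shows that $S_p$ is an iterated cosyzygy of $k$, so it has exactly one non-free indecomposable summand. The map $S_p\to(S_+)_p$ splits off $kx^p$. Hence $Q_p$ is free.

For the induction step let $y$ span the lowest weight space of $W$. Then $W/ky\cong S^{a-1}V$ over $U_1$, and
\[
0\to Q_{m-1}\xrightarrow{\ y\ }Q_m\to(Q/yQ)_m\to0
\]
is exact. For $m\ge p-a+1$ the first two terms are free, and hence so is the third.
\end{proof}

\subsection{The cohomology of $G_1$}
\begin{proposition}\label{prop:formal}
In the derived category of graded $(G^{(1)},S^p)$-modules,
\[
\tau_{\ge1}\RHom_{G_1}(k,S)\cong\bigoplus_{j\ge1}\bigoplus_tM_j^{\Fr}(-t)^{\oplus c_{jt}}[-j].
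\]
All Tate cohomology modules $\widehat H^j(G_1,S)$ are supported in codimension $\ge\ell-1$.
\end{proposition}
\begin{proof}
Write $\underline{\RHom}$ for the complex computing Tate cohomology. We use three facts from \cite[Proposition 4.16, Lemma 10.2, Proposition B.5]{RSV1}.
\begin{enumerate}
\item $T(i)$ is projective over $G_1$, and hence over $B_1$, for $i\ge p-1$.
\item For $i\le p-2$, the complex $\underline{\RHom}_{B_1}(k,T(i))$ is formal over $B^{(1)}$. Its cohomology in degree $j$ is $(jp\omega)$ if $i=0$ and $j$ is even, or if $i=p-2$ and $j$ is odd. Otherwise it is zero.
\item For a $G$-module $Q$ there is a natural isomorphism
\[
\underline{\RHom}_{G_1}(k,Q)\cong R\Ind_{B^{(1)}}^{G^{(1)}}\underline{\RHom}_{B_1}(k,Q).
\]
\end{enumerate}
By Lemma \ref{lem:period}, $\underline{\RHom}_{B_1}(k,S)\cong\underline{\RHom}_{B_1}(k,\Theta)\otimes S_+^p$. Therefore
\[
\underline{\RHom}_{G_1}(k,S)\cong\bigoplus_{j\in\ZZ}\bigoplus_t\bigl(R\Ind_B^G((j\omega)\otimes S_+)\bigr)^{\Fr}(-t)^{\oplus c_{jt}}[-j].
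\]
Each term is supported on $G\cdot\Spec S_+$. This set has dimension $\le n+1$, whereas $\dim W=\ell+n$. We always have $R^{>1}\Ind_B^G=0$, and $R^1\Ind_B^G((j\omega)\otimes S_+)=0$ for $j\ge0$. Since Tate cohomology agrees with ordinary cohomology in positive degrees, the result follows.
\end{proof}

\subsection{Stable syzygies}
The next lemma is the graded form of the resolution conjecture \cite[Conjecture 7.5]{RSV1} in the present setting.

\begin{lemma}\label{lem:res}
If a graded $(G,S)$-module $N$ has a good filtration, then there is a surjection $T'\otimes S\to N$, with $T'$ a graded tilting module, whose kernel has a good filtration.
\end{lemma}
\begin{proof}
Let $U^+$ be the unipotent subgroup opposite to $U$. The $U^+$-invariants of a finitely generated $G$-algebra form a finitely generated algebra \cite{Gr}. Applied to the square zero extension $S\oplus N$, this shows that $N^{U^+}$ is a finitely generated $S^{U^+}$-module. Choose finitely many homogeneous weight vectors generating it. They correspond to maps $\Delta(\lambda)\to N$, which extend to $T(\lambda)$ because $N$ has a good filtration.

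Every representation is a quotient of a tilting module \cite[Lemma 9.2]{RSV1}. So after adding further summands we obtain a surjection $T'\otimes S\to N$ which is also surjective on $U^+$-invariants. It then stays surjective under every $\Hom_G(\Delta(\lambda),-)$. Its kernel $N'$ therefore satisfies $\Ext^1_G(\Delta(\lambda),N')=0$ for all $\lambda$, and so has a good filtration.
\end{proof}

As in \cite[\S\S7--8]{RSV1}, we denote such a kernel by $\Omega_sN$. We let $\tilde\Omega_s^iN$ be the module obtained from $\Omega_s^iN$ by removing the summands that are free over $S$. It is well defined up to isomorphism.

\begin{lemma}\label{lem:K}
For $1\le j\le\ell-3$ the module $K_j$ is indecomposable and not free, and $\tilde\Omega_s^{j+1}M_j=K_j$. For $j\ge\ell-2$ we have $\tilde\Omega_s^{j+1}M_j=0$.
\end{lemma}
\begin{proof}
The kernel of $W\to(S_+)_1$ consists of the multiples of the lowest weight vector of $V$, so as a $B$-module it is $(-\omega)\otimes F$. Hence the Koszul resolution of $(j\omega)\otimes S_+$ has terms $((j-i)\omega)\otimes\wedge^iF\otimes S(-i)$. Apply $R\Ind_B^G$, using the tensor identity and the cohomology of line bundles on $\mathbb P^1$. As in \cite[Proposition 11.1]{RSV1}, this gives exact sequences
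\begin{gather}
0\to K_j\to\wedge^jF\otimes S(-j)\to\dots\to S^{j-1}V\otimes F\otimes S(-1)\to S^jV\otimes S\to M_j\to0,\label{eq:res1}\\
0\to\Delta(\ell-j-2)\otimes\wedge^\ell F\otimes S(-\ell)\to\dots\to\wedge^{j+2}F\otimes S(-j-2)\to K_j\to0.\label{eq:res2}
\end{gather}
In particular $K_{\ell-2}=S(-\ell)$, and $K_j=0$ for $j>\ell-2$.

The module $S^iV$ has a tilting resolution of length $\le i$. Dually, $\Delta(i)$ has a tilting coresolution of length $\le i$. Since $\Delta(i)$ occurs in homological degree $i$ in \eqref{eq:res2}, $K_j$ has a good filtration.

Now replace each $S^iV$ in \eqref{eq:res1} by its tilting resolution. This is possible because there are no higher extensions between $(G,S)$-modules of the form $T'\otimes S$ with $T'$ tilting. We obtain an exact sequence
\[
0\to K_j\to T_j\otimes S\to\dots\to T_0\otimes S\to M_j\to0
\]
with all $T_i$ tilting. Working from the left, all its kernels have good filtrations. So we may take $\Omega_s^{j+1}M_j=K_j$.

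Let $j\le\ell-3$. As $M_j$ is supported in codimension $\ge\ell-1\ge j+2$, the $S$-dual of \eqref{eq:res1} is exact. Writing $K_j^\vee=\Hom_S(K_j,S)$, we find
\[
\bigoplus_{i>0}\Ext_S^i(K_j^\vee,S)=M_j.
\]
This $(G,S)$-module is indecomposable, since it is generated by its degree zero part $S^jV$. Hence $K_j$ is not free, and in any decomposition of the reflexive module $K_j$ into two summands, one summand is free over $S$. But every linear form on $K_j$ extends to $\wedge^jF\otimes S(-j)$, while $K_j$ lives in degrees $\ge j+2$. So no linear form on $K_j$ is surjective, and the free summand is zero.
\end{proof}

\subsection{Proof of \eqref{eq:binary}}
We use \cite[Theorem 8.2]{RSV1}, which states the following. Let a reductive group act on a graded polynomial ring with a good filtration, and assume the conclusion of Lemma \ref{lem:res}. Let $Q^\bullet$ be an equivariant complex in degrees $\ge0$ of finitely generated graded free modules with good filtrations. Assume that all $H^j(Q^\bullet)$ and the dual of $H^0(Q^\bullet)$ have good filtrations, and that $\tau_{\ge1}Q^\bullet$ is formal. Then $H^0(Q^\bullet)$ is the direct sum of $\bigoplus_{j\ge1}\tilde\Omega_s^{j+1}H^j(Q^\bullet)$ and the free module on a graded tilting module.

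We apply this to $(G^{(1)},S^p)$ and $Q^\bullet=\Hom_{G_1}(P_\bullet,S)$. Here $P_\bullet$ is a resolution of $k$ by tilting modules that are projective over $G_1$, which exists by \cite[Lemma 9.2]{RSV1}. The terms of $Q^\bullet$ are $S^p$-summands of sums of copies of $S$, so they are free. By van der Kallen's theorem \cite[Corollary 2.2]{vdK}, for $\SL_2$ the functors $H^j(G_1,-)$ preserve good filtrations. So the terms and the cohomology of $Q^\bullet$ have good filtrations. Formality is Proposition \ref{prop:formal}.

It remains to consider the dual of $S^{G_1}$. The kernel and cokernel of the norm map $S_{G_1}\to S^{G_1}$ are Tate cohomology modules, so they are supported in codimension $\ge\ell-1\ge2$. Hence
\[
\Hom_{S^p}(S^{G_1},S^p)\cong\Hom_{S^p}(S_{G_1},S^p)=(S^\vee)^{G_1}.
\]
As $S^\vee$ is a shift of $S$, this module has a good filtration.

The decomposition \eqref{eq:binary} now follows from Proposition \ref{prop:formal} and Lemma \ref{lem:K}.

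\subsection{The summands that occur}
We prove Theorem \ref{th:binary}(1); its first assertion is part of Lemma \ref{lem:K}. We have $c_{j0}=1$ if $j$ is even or $p=2$. So let $j$ and $p$ be odd. If all $d_i$ are even then $\Theta$ has only even weights, and all $c_{jt}$ vanish.

Suppose that $a=d_i$ is odd, and evaluate characters at $q=e^{\pi\sqrt{-1}/p}$. The character of $T(b)$ takes the value $0$ for $b\ge p-1$, and the value $\sin((b+1)\pi/p)/\sin(\pi/p)$ for $b\le p-2$. The latter is at least $1$, with equality only for $b=0$ and $b=p-2$. The character of $\Sym^{p-1-a}(S^aV)$ is the balanced Gaussian binomial coefficient $\binom{p-1}{a}_q$, which takes the value $1$. The weights of this module are odd, so it has $T(p-2)$ as a summand. Hence some $c_{jt}$ is non-zero.

\subsection{Computing $T$}
Let $z$ record the grading, and let $\chi_l$ be the character of $S^lV$. Characters of $G^{(1)}$-modules are written as characters of $\SL_2$. Let $h_m(z)$ be the Hilbert series of the weight space of weight $m\omega$ in $\bar S=S/S^p_{>0}S$, and put
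\[
c_j=\sum_tc_{jt}z^t,\qquad e_l=\sum_{i=0}^l\bigl(h_{p(l-2i)}-h_{p(l-2i)+2}\bigr).
\]
We claim that
\begin{equation}\label{eq:chT}
\ch T=c_{\ell-2}z^{p\ell}+\sum_{l\ge0}e_l\chi_l-\sum_{j\ge1}c_j\sum_{i=0}^j(-1)^{j-i}z^{pi}\ch(\wedge^iF)\,\chi_{j-i}.
\end{equation}
The right-hand side is read as a formal combination of the $\chi_l$, each of which receives finitely many contributions.

Since the $H^j(G_1,S)$ have good filtrations, the Hochschild--Serre spectral sequence shows that the coefficient of $\chi_l$ in $\sum_j(-1)^j\ch H^j(G_1,S)$ is the graded Euler characteristic of $H^*(G,(S^lV)^{\Fr}\otimes S)$. The Euler characteristic of a representation of $G$ is the dimension of its weight space of weight $0$ minus that of weight $2\omega$. As $S$ and $S^p\otimes\bar S$ have the same character, we get
\[
\sum_{j\ge0}(-1)^j\ch H^j(G_1,S)=\ch(S^p)\sum_{l\ge0}e_l\chi_l.
\]
Substitute \eqref{eq:binary} for $j=0$, and Proposition \ref{prop:formal} together with \eqref{eq:res1} for $j\ge1$. The characters of $K_1,\dots,K_{\ell-3}$ cancel, and $K_{\ell-2}$ contributes the first term of \eqref{eq:chT}. This proves the claim.

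Finally we bound the weights of $T$. Note that $s\ge\ell\ge3$. The weights of $\bar S$ are at most $(p-1)s<ps-2$, so $e_{l+2}=e_l$ for $l\ge s-2$. Since $W$ has at least two positive weights, the weights of $\wedge^iF$ are at most $s-2$. If $l$ runs over one parity class, the coefficient of $\chi_m$ in $\chi_u\sum_l\chi_l$ is $\min(m,u)+1$ or $0$, according to the parity of $m$. It follows that for $m\ge s-2$ the coefficient of $\chi_m$ in \eqref{eq:chT} depends only on the parity of $m$. As $T$ is finite dimensional, these coefficients vanish. This completes the proof of Theorem \ref{th:binary}.

\begin{example}
We ignore the grading. For $W=V^{\oplus4}$ and $p=3$ the formulas give $8$ copies of $K_1$ and $\ch T=211\chi_0+8\chi_1$, in agreement with \cite[\S1]{Ly}. For $W=V\oplus S^3V$ and $p=5$ they give $2$ copies of the rank two module $K_1$ and $\ch T=33\chi_0+32\chi_1+8\chi_2$. The ranks add up to $125=p^{\dim W-\dim G}$, as they should.
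\end{example}

\end{document}
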